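\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{hyp}[thm]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}

\title{Factorization of automorphic Hodge structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

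\begin{abstract}
For unitary groups in an even number of variables, and under local hypotheses, we prove quadratic relations between the periods of a cusp form over real cycles on Shimura varieties of different signatures. We deduce that the Hodge structure of the cusp form is a tensor product over the infinite places, provided that a determinant of algebraic numbers attached to the definite unitary group does not vanish.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The purpose of this paper is to lift the factorization of automorphic periods from numbers to Hodge structures.

The model is the case of Hilbert modular forms. Shimura \cite{Sh} predicted that the Petersson norm of an arithmetic form on a quaternion algebra is a product of invariants indexed by the split real places; see Harris \cite{Ha} and Yoshida \cite{Yo}. Lin \cite{Lin} proved the analogue for unitary groups, under regularity or non-vanishing conditions. Her theorem enters the work of Grobner, Harris and Lin on Deligne's conjecture \cite{GHL}. The expected reason for all these relations is that the motive itself is a tensor product. For the Hodge structure of a Hilbert modular form this is a conjecture of Oda \cite{Oda}, and in general it belongs to the plectic picture of \cite{NS}. Ichino and Prasanna \cite{IP} compared the Hodge structures of two quaternionic Shimura varieties with the same split real places.

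Let $F$ be a CM field, $F^+$ its maximal totally real subfield, $\Sigma$ the set of real places of $F^+$, and $d=\#\Sigma$. Let $n=2m$, and let $\pi$ be an automorphic representation of the definite unitary group of rank $n$, with trivial central character and cuspidal base change. Let $I$ be a map from $\Sigma$ to the even integers in $[0,m)$. The unitary group of signature $(n-I(\sigma),I(\sigma))$ has the same finite adelic points as the definite one, and $\pi$ cuts out a Hodge structure $H^{(I)}(\pi)$ in the middle cohomology of its Shimura variety. We write $I_\sigma$ for the signature equal to $I$ at $\sigma$ and to $0$ elsewhere. The Tate conjecture predicts the following.

\begin{conj}\label{conj}
There is an isomorphism $H^{(I)}(\pi)\cong\bigotimes_{\sigma\in\Sigma}H^{(I_\sigma)}(\pi)$ of rational Hodge structures with coefficients in a number field.
\end{conj}

A Petersson norm is one number attached to one Hodge line. Conjecture \ref{conj} concerns the position of all the Hodge lines relative to the Betti cohomology. For $n=6$ and $d=2$ it says that a Hodge structure of rank $225$ is determined by two of rank $15$. Critical $L$-values are not expected to carry this much information.

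We use instead the cycles fixed by antiholomorphic involutions. Let $\cE$ be the set of discrete series of the weight of $\pi$, for all even signatures together. It has $2^{(n-2)d}$ elements. By varying the cycles at a finite set $T$ of split places, we arrange the periods of the member $\ep\in\cE$ in a square matrix $Z_\ep$ of size at least $2^{(n-2)\#T}$. The contragredient gives a second matrix $Z'_\ep$. For the definite member $\ep=0$ the entries are finite sums of values of an algebraic automorphic form. Our main theorem is the following (cf.\ Theorem \ref{main}).

\begin{thm}\label{A}
Assume the local Hypothesis \ref{hyp}. Then Conjecture \ref{conj} is true for all $I$, provided that for some $T$
\begin{equation}\tag{NV}
\rk Z_0\cdot\rk Z_0'\ \geq\ 2^{(n-2)d}.
\end{equation}
\end{thm}

It rests on the following period relations, which need no non-vanishing condition (cf.\ Theorem \ref{relation}).

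\begin{thm}\label{B}
Assume Hypothesis \ref{hyp}. There are constants $c_\sigma(\ep'_\sigma,\ep_\sigma)$, depending only on the weight at $\sigma$, such that for all $T$, all $\ep\in\cE$ and all indices $i,j,k,l$,
\[
Z_\ep(i,j)\,Z'_\ep(k,l)=\sum_{\ep'\in\cE}\Big(\prod_{\sigma\in\Sigma}c_\sigma(\ep'_\sigma,\ep_\sigma)\Big)Z_{\ep'}(k,j)\,Z'_{\ep'}(i,l).
\]
In particular $\rk Z_\ep\cdot\rk Z'_\ep\leq 2^{(n-2)d}$, however large $T$ is.
\end{thm}

Thus (NV) says that the rank is as large as it can be. It involves no Shimura variety of positive dimension, and for given $\pi$ and $T$ it is a finite computation with algebraic numbers. We expect it to hold whenever $Z_0\neq0$. Indeed Theorem \ref{B} has the shape of the Fierz identity for Clifford algebras, and $2^{(m-1)d}$ is the dimension of a tensor product of $d$ half-spin representations. However, \emph{we do not prove (NV), nor have we verified it in an example}. Theorem \ref{A} is conditional in this sense. We also do not treat odd ranks or odd signatures, and we do not compare de Rham or \'etale realizations.

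To prove Theorem \ref{B} we compare the relative trace formula for $O(n)\backslash U(n)/O(n)$ with itself. The orbits with given invariants are indexed by a group $L^\times/L^{\times2}$, and the comparison is Poisson summation on this group. At the infinite places it mixes all the signatures. At a split place it exchanges two matrix indices.

Several ideas come from elsewhere. For $GL_2$, cycle periods are products of two Fourier coefficients of half-integral weight \cite{Ko}, and Jacquet \cite{Ja} proposed a generalization to $GL_n$. This suggested Theorem \ref{B}, although no metaplectic group appears below. Poisson summation on $L^\times/L^{\times2}$ is the method of O'Dorney \cite{OD}. The local identity we need, Proposition \ref{FL}, is an analogue of a reflection law which he proved for $n=3$ at odd primes and conjectured for odd $n$. We include a proof by $p$-adic integration and Tate duality, in the manner of Groechenig, Wyss and Ziegler \cite{GWZ}. The passage from the unit to the whole Hecke algebra is a global argument in the spirit of Clozel \cite{Cl}.

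\section{Preliminaries}

\subsection{Basic notation}
We fix $n=2m\geq4$ and write $\A$ for the adeles of $F^+$. Let $S$ be the set of finite places of $F^+$ ramified in $F$, and $T_0$ the set of places above the primes $\leq n+1$. We assume throughout that $S\neq\varnothing$ and that the places in $T_0$ split in $F$.

A \emph{signature} is a map $I$ from $\Sigma$ to the even integers in $[0,m]$. Let $V_I$ be the hermitian space of dimension $n$, determinant $1$ and signature $(n-I(\sigma),I(\sigma))$. These spaces represent the similitude classes of determinant $1$. Put $G_I=GU(V_I)/\Gm$. We identify all the $V_I$ over $\A_f$ with the standard space $V_0=F^n$, and write $G_v$ for the common group at a finite place $v$. For $v\notin S$, let $K_v\subset G_v$ be the image of the stabilizer of the standard lattice. It is given volume $1$.

If $k$ is a $p$-adic field, $\cO$ is its ring of integers, $\varpi$ a uniformizer and $\kappa$ the residue field.

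\subsection{Local hypotheses}\label{types}
Let $v\in S$, $k=F_v^+$ and $F_v=k(\sqrt\varpi)$. Let $L/k$ be unramified of degree $n$, with $\cO_L=\cO[X]$. Choose $\alpha\in\cO_L^\times$ such that the form $\tr(\alpha x^2)$ has square determinant. We identify $V_{0,v}$ with $L\otimes F_v$, with the form $\tr(\alpha x\bar y)$. Let $\mathfrak g_\cO$ be the lattice of skew-hermitian operators preserving $\cO_L\otimes\cO_{F_v}$. We fix a large integer $e$ and a character $\psi_0$ of $k$ of conductor $\cO$, and put
\[
U_v=\exp(\varpi^e\mathfrak g_\cO),\qquad \psi_v(\exp Y)=\psi_0\big(\varpi^{-2e-1}\tr(\sqrt\varpi\,XY)\big).
\]
Then $\psi_v$ is a character of $U_v$. Choose $t_v\in\cO_L^\times$ whose square is a non-square in $\cO^\times$. It is a similitude whose multiplier is not a norm from $F_v$, and it normalizes $(U_v,\psi_v)$. Let $C_v$ be the torus centralizing $L$ in the unitary group.

\begin{lem}\label{type}
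The character $\psi_v$ is non-trivial on $U_v\cap N$ for the unipotent radical $N$ of every proper parabolic subgroup. It occurs at most once in each irreducible representation of $U(V_{0,v})$.
\end{lem}

\begin{proof}
After scaling, the linear forms on the Lie algebra which induce $\psi_v$ are the hermitian operators congruent to $X$ modulo $\varpi^e$. Their characteristic polynomials are irreducible over $F_v$, so none lies in a proper parabolic subalgebra. This gives the first assertion. By Hensel's lemma each of them is $U_v$-conjugate to an element of $X+\varpi^e\cO_L$. Hence only elements of $C_vU_v$ intertwine $\psi_v$, and the Hecke algebra of $\psi_v$ is commutative.
\end{proof}

A vector is \emph{of type $\psi$} if, for each $v\in S$, it is fixed by $t_v$ and transforms by $\psi_v$ under $U_v$. By Lemma \ref{type}, automorphic functions of type $\psi$ are cuspidal.

\begin{hyp}\label{hyp}
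The field $F$ is as in \S1.1, and $\pi$ is an automorphic representation of $G_0(\A)$ with trivial central character such that:
\begin{enumerate}
\item $\pi_\infty$ is dual to an algebraic representation $\cV$ which has a non-zero vector fixed by $\prod_\sigma O(n)$ (for example $\cV$ is trivial);
\item $\pi_v$ is $K_v$-spherical for finite $v\notin S$;
\item $\pi$ has a non-zero vector of type $\psi$, and its base change $\Pi$ to $GL_n(\A_F)$ is supercuspidal above $S$.
\end{enumerate}
\end{hyp}

\subsection{The Hodge structures}
Let $\cE_\sigma$ be the set of discrete series of the groups $GU(n-p,p)/\R^\times$, for even $p\leq m$, with the central and infinitesimal characters of $\pi_\sigma$. There are $\binom np$ of them if $p<m$ and $\frac12\binom nm$ if $p=m$, so $\#\cE_\sigma=2^{n-2}$. The member with $p=0$ is denoted by $0$. Put $\cE=\prod_\sigma\cE_\sigma$. We write $\pi_\ep$ for the representation indexed by $\ep$, and $\cE_I$ for the subset of signature $I$.

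We use two known results. First, every discrete automorphic representation of a unitary group has an isobaric base change. If this is cuspidal, the representation has multiplicity one and its local components lie in the corresponding $L$-packets \cite{KMSW}. Second, an isobaric representation of $GL_n(\A_F)$ is determined by its components at almost all places split over $F^+$ \cite{Ra}.

Call two cuspidal representations of the groups $G_I(\A)$ \emph{equivalent} if they agree at almost all split places. They then have the same base change and central character, so they agree at all split places. Let $\pi_{\rm sp}$ be the product of the split components of $\pi$.

\begin{lem}\label{mult}
In the sum of the cuspidal representations of $G_I(\A)$ equivalent to $\pi$, consider the vectors of type $\psi$ which are fixed by $K_v$ for all inert $v$. They form a space $\bigoplus_{\ep\in\cE_I}\pi_\ep\otimes\pi_{\rm sp}\otimes M_\ep$ with $\dim M_\ep\leq1$.
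\end{lem}

\begin{proof}
The subgroup generated by $G_I(F^+)$, the centre and $U(V_I)(\A)$ has index two in $G_I(\A)$, and does not contain $t_v$ for $v\in S$. So these forms are determined by their restrictions to $U(V_I)(\A)$. The constituents of the restrictions have base change $\Pi$. Their local packets are discrete series packets at infinity, are singletons at $S$, and have one $K_v$-spherical member at an inert place. We conclude by multiplicity one and Lemma \ref{type}.
\end{proof}

Suppose that $I(\sigma)<m$ for all $\sigma$. Let $Sh_I$ be the Shimura variety of $G_I$. In its middle Betti cohomology with coefficients in $\cV_{\Qb}$, take the classes of type $\psi$ fixed by the inert $K_v$. We define $H^{(I)}(\pi)$ to be the multiplicity space of $\pi_{\rm sp}$ in this space.

The boundary cohomology has no vector of type $\psi$. So these classes are cuspidal and lift uniquely to compactly supported cohomology. By Lemma \ref{mult} and \cite{BW},
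\[
H^{(I)}(\pi)\otimes_{\Qb}\C=\bigoplus_{\ep\in\cE_I}H_\ep,\qquad \dim H_\ep=\dim M_\ep\leq1 .
\]
Each $H_\ep$ is of pure Hodge type. This type is a sum over $\sigma$ of terms depending only on $\ep_\sigma$, and the term is $(0,0)$ if $\ep_\sigma=0$.

An automorphism $\tau$ of $\Qb$ carries $H^{(I)}(\pi)$ to $H^{(I)}(\pi^\tau)$, and $\pi^\tau$ again satisfies Hypothesis \ref{hyp}, with $\psi_0^\tau$ in place of $\psi_0$. Conjecture \ref{conj} asks for a $\Qb$-linear isomorphism all of whose conjugates respect the Hodge decompositions.

\section{Orthogonal periods}

\subsection{Real structures}
Let $k$ be $F^+$ or one of its completions. A \emph{real structure} on a hermitian space over $F\otimes k$ is an antilinear involution $s$ with $\langle sx,sy\rangle=\overline{\langle x,y\rangle}$. Its fixed points form a quadratic space over $k$. Let $\mathcal X$ be the set of real structures for which this space has square determinant. The group $G$ acts on $\mathcal X$, and the stabilizer $H_s$ is the projective orthogonal similitude group.

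A pair $(s,s')$ is \emph{regular} if $\theta=ss'$ has separable characteristic polynomial $f$. Choose $u\in F\otimes k$ of norm $1$ with $u-\theta$ invertible, and an invertible $\lambda$ with $\bar\lambda=-\lambda$. Then
\[
X=\lambda(u+\theta)(u-\theta)^{-1}
\]
is self-adjoint and commutes with $s$. Let $g\in k[x]$ be its characteristic polynomial, $L=k[X]$ and $B=L^\times/L^{\times2}$. The fixed space of $s$ is isomorphic to $L$ with a form
\[
q^a(x)=\tr\big(ax^2/g'(X)\big),\qquad a\in B .
\]
The form $q^1$ is split, and $\det q^a=\delta\,Na$, where $\delta=(-1)^m$.

A M\"obius change of $X$ multiplies $g'(X)$ by a scalar times an $(n-2)$-nd power. Since $n$ is even, the class of $a$ in $B/k^\times$ does not depend on the choices. The determinants attached to $s$ and $s'$ differ by a factor depending only on $f$. So, if $f$ occurs at all, the orbits of pairs with polynomial $f$, on all the spaces $V_I$ together, correspond to the classes $a\in B/k^\times$ with $Na=\delta$. The stabilizer is the finite group $\{z\in L^\times:z^2\in k^\times\}/k^\times$.

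\subsection{An involution on orbital integrals}
Let $k$ be local. A \emph{test function} $\Psi$ is a finite sum of products $\Phi\otimes\Phi'$ with $\Phi,\Phi'\in C_c^\infty(\mathcal X)$. At a real place it is a family of such sums, one for each $p$. Its orbital integrals are
\[
O_\Psi(f,a)=\int_G\Psi(gs,gs')\,dg .
\]
For fixed $f$ they lie in the space $\mathcal I_f$ of functions on $B$ which are $k^\times$-invariant and supported on $Na=\delta$. By the Dixmier--Malliavin theorem, a function in $C_c^\infty(G)$ and two base points in $\mathcal X$ give a test function with the same orbital integrals and relative characters.

Let $(\ ,\ )$ be the Hilbert symbol on $B$, and $\gamma(a)$ the Weil index of $q^a$. For $c\in k^\times$ we have
\begin{equation}\label{weil}
\gamma(ab)=\gamma(a)\gamma(b)(a,b),\qquad \gamma(ca)=\gamma(a)\,(c,Na)_k .
\end{equation}
For a function $O$ on $B$ we put
\[
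\widehat O(a)=|B|^{-1/2}\sum_b(a,b)O(b),\qquad \cF O(a)=|B|^{-1/2}\sum_b\gamma(ab)O(b).
\]
Thus $\cF O=\gamma\cdot\widehat{\gamma O}$. By (\ref{weil}), $\cF$ commutes with the projector onto $\mathcal I_f$, and $\cF^2O(a)=O(-a)$. So $\cF$ induces an involution of $\mathcal I_f$. This involution depends neither on $X$ nor on the additive character.

We say that $\Psi$ and $\Psi^*$ \emph{match} if $O_{\Psi^*}=\cF O_\Psi$ for all $f$. Every smooth compactly supported function on the manifold of regular orbits is an orbital integral. A test function with such orbital integrals will be called \emph{regular}. It is matched by another regular one.

\begin{lem}\label{poisson}
Let $f$ be the polynomial of a regular pair over $F^+$. Let $O_v\in\mathcal I_{f}$ be given at each place, equal for almost all $v$ to the indicator function of the scalar multiples of the units of norm $\delta$. Then
\[
\sum_{a\in B/F^{+\times}}\prod_vO_v(a)=\sum_{a\in B/F^{+\times}}\prod_v\cF O_v(a).
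\]
\end{lem}

\begin{proof}
Choose a finite set $R$ of places outside which all data are unramified, such that the ring of $R$-integers is principal. Outside $R$, replace $O_v$ by the indicator function of the units, which is fixed by $\cF$. An $R$-unit which is a square at all places of $R$ is a square. It follows that each side is the same constant multiple of the corresponding modified sum over $a\in B$.

Now $\prod_v\gamma(a)=1$ for $a\in B$, and $B$ is its own orthogonal in $\A_L^\times/\A_L^{\times2}$. The two modified sums are equal by Poisson summation.
\end{proof}

\subsection{Unramified places}
Let $k$ be $p$-adic with $p$ odd, and let $g\in\cO[x]$ be monic and separable of degree $n$. Let $N_g(a)$ be the number of self-dual lattices in $(L,q^a)$ which are stable under $X$.

\begin{prop}\label{FL}
We have $\widehat{N_g}=N_g$.
\end{prop}

We shall write $N_g$ as an average of indicator functions of subgroups which are their own orthogonals. These subgroups come from the next lemma. A \emph{hermitian line bundle} on a curve with an involution $\iota$ is a line bundle $\cL$ with a symmetric trivialization of $\cL\otimes\iota^*\cL$.

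\begin{lem}\label{tate}
Let $C\to C'$ be a ramified double cover of smooth projective geometrically connected curves over $k$. Let $\mathbf L$ be the algebra of its ramification points. The restrictions of hermitian line bundles to these points form a subgroup of $\mathbf L^\times/\mathbf L^{\times2}$ which is its own orthogonal.
\end{lem}

\begin{proof}
Let $U\subset C'$ be the complement of the branch locus, $\mathcal T$ the norm one torus over $U$, and $\Lambda$ its $2$-adic Tate module. Hermitian line bundles over $U$ are classified by $H^1(U,\mathcal T)$.

Near a branch point the cover is $k'((\sqrt z))/k'((z))$. Over $k'((z))$ both $H^1(\mathcal T)$ and $H^2(\Lambda)$ are $k'^\times/k'^{\times2}$. In particular every class over $U$ extends to $C$.

The geometric cohomology of $\Lambda\otimes\mathbb Q$ is the rational Tate module of the Prym variety, which has no Galois cohomology since $p\neq2$. So the groups $H^i(U,\Lambda)$ and $H^i_c(U,\Lambda)$ are finite, and the Kummer map $H^1(U,\mathcal T)\to H^2(U,\Lambda)$ is onto. The exact sequence
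\[
H^2(U,\Lambda)\longrightarrow\mathbf L^\times/\mathbf L^{\times2}\longrightarrow H^3_c(U,\Lambda)
\]
is self-dual, by Poincar\'e duality combined with local Tate duality. The pairing on the middle term sends $a,b$ to the residue of the symbol $\{a,z,b\}$, which is the Hilbert symbol.
\end{proof}

\begin{proof}[Proof of Proposition \ref{FL}]
\emph{Step 1: a moduli space.} Let $\iota(y)=-y$ on $\mathbb P^1$, and let $r$ be a large even integer. Consider triples $(E,b,\phi)$ over $\cO$-schemes, where $E$ is a vector bundle of rank $n$ on $\mathbb P^1$, the pairing $b:E\otimes\iota^*E\to\cO_{\mathbb P^1}$ is perfect and symmetric, and $\phi:E\to E(2r)$ is self-adjoint. The fibres at $0$ and $\infty$ are quadratic spaces with self-adjoint operators $\phi_0,\phi_\infty$. The characteristic polynomial of $\phi$ has the form $P(x,y^2)$. It defines a spectral curve $C_P$ with an involution.

In the affine space of such $P$, let $\mathcal A$ be the open set where $C_P$ is geometrically integral and \'etale above $\infty$. Let $\mathcal M$ be the stack of triples above $\mathcal A$. Its points are torsion-free sheaves $\cL$ of rank one on $C_P$, with a hermitian duality. Such a sheaf has only scalar endomorphisms and no non-zero map to a negative twist of itself. Hence $\mathcal M$ is smooth over $\cO$, with automorphism groups $\mu_2$.

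Over a field, write $E=\bigoplus\cO(e_i)$ with $e_1\geq\dots\geq e_n$, and call $w=e_1-e_n$ the width. Over $\kappa$ or an algebraically closed field there are boundedly many $(E,b)$ of each type, since $b$ is determined by a symmetric form on the part of degree zero. Up to errors bounded in terms of $n$, the group $\mathrm{Aut}(E,b)$ has dimension $\frac12\sum_{i,j}(e_i-e_j)^+$, and the space of $\phi$ has dimension $\frac12\sum_{i,j}(e_i-e_j+2r)^+$. So the corresponding stratum has dimension at most
\[
rn^2-\tfrac12\sum_{i<j}\min(e_i-e_j,2r)+O(1).
\]
Integrality of $C_P$ forces $e_i-e_{i+1}\leq2r$. So the stratum has codimension at least $w/2-O(1)$. Moreover the proportion of $\kappa$-points of width $\geq w$ tends to $0$ as $w\to\infty$, uniformly in $r$.

For bounded width and large $r$, evaluation of $\phi$ at any point is surjective. Non-cyclic matrices have codimension $3$, and non-cyclic symmetric matrices have codimension $2$. Therefore $\cL$ is invertible outside a closed substack of codimension at least $2$.

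The invertible locus is a torsor under the smooth Picard stack of hermitian line bundles. It is trivialized by the pull-back of $\cO(r(n-1))$ with the trace form divided by $\partial P/\partial x$. It carries a nowhere vanishing top form which is translation invariant, because line bundles on $\mathcal A$ are trivial. This form extends to a nowhere vanishing form on $\mathcal M$. So it defines the canonical measure on $\mathcal M(\cO)$, the one obtained by counting points modulo powers of $\varpi$.

Fix a neighbourhood $\Omega$ of $g$ on which $L$ and $N_g$ are constant. Let $D_r(a)$ be the measure of the set of points of $\mathcal M(\cO)$ such that $\phi_0$ has polynomial in $\Omega$ and class $a$. We compute it in two ways.

\emph{Step 2: integration over the spectral curves.} For almost all $P\in\mathcal A(\cO)$ the generic fibre of $C_P$ is smooth. Then $C_P$ is normal, with integral special fibre. So a $k$-point above $P$ extends to a reflexive sheaf, uniquely up to powers of $\varpi$, and its direct image is a vector bundle. After rescaling, either $b$ or $\varpi^{-1}b$ is perfect. The first case occurs exactly when the class of $\phi_\infty$ is represented by a unit.

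The $\cO$-points above $P$ therefore form the group of hermitian line bundles on the generic fibre with unit class at $\infty$, with a Haar measure. The unit classes at $\infty$ form a subgroup which is its own orthogonal. By Lemma \ref{tate}, so do the classes at $0$ of these $\cO$-points. The indicator function of such a subgroup is its own Fourier transform. Integrating over $P$, we get $\widehat{D_r}=D_r$.

\emph{Step 3: integration over the bundles.} Fix the reduction of $(E,b)$ and let $r\to\infty$. Then $\phi_0$, $\phi_\infty$ and the values of $\phi\bmod\varpi$ at any finite set of closed points disjoint from its image under $\iota$ become independent and uniform.

With probability tending to $1$, every cycle type occurs among the factorizations of $P\bmod\varpi$ at closed points. The arithmetic monodromy group is then $\mathfrak S_n$, the geometric one contains $\mathfrak A_n$, and the special fibre of $C_P$ is geometrically integral.

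By the Weyl integration formula, the probability that $\phi_0$ has polynomial in $\Omega$ and class $a$ is $N_g(a)$ times a factor depending only on $\Omega$ and a factor depending only on the unimodular form at $0$, whose determinant must be $\delta Na$. Summing over $(E,b)$ and using the estimate of Step 1, we find that $D_r$ tends to a non-zero multiple of $c(Na)N_g(a)$. Here $c$ is a non-zero function on $\cO^\times/\cO^{\times2}$, independent of $g$.

So $c(Na)N_g(a)$ is its own Fourier transform. If $g$ has separable reduction, $N_g$ is the indicator function of the units, and this forces $c$ to be constant.
\end{proof}

For finite $v\notin S\cup T_0$, let $\mathbf 1_v$ be the indicator function of the elements of $\mathcal X$ preserving the standard lattice. We call $\mathbf b_v=\mathbf 1_v\otimes\mathbf 1_v$ the \emph{basic function}.

\begin{cor}\label{basic}
The basic function matches itself.
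\end{cor}

\begin{proof}
We may assume that $f$ is integral. As $\#\kappa>n+1$, we can choose $u$ and $\lambda$ such that $u-\theta$ and $\lambda$ are units. A lattice is then stable under $\theta$ if and only if it is stable under $X$. Hence the orbital integral is $N_g(a)+N_g(\varpi a)$ on $Na=\delta$. This is twice the projection of $N_g$ to $\mathcal I_f$. For an unramified additive character, $\gamma=1$ on the support of $N_g$. So $\cF N_g=N_g$ by Proposition \ref{FL}.
\end{proof}

\subsection{Ramified places}
Let $v\in S$ and keep the notation of \S\ref{types}. Let $s$ be the conjugation of $L\otimes F_v$, and put $s'=s\,(1+\sqrt\varpi X)(1-\sqrt\varpi X)^{-1}$. Both are fixed by $t_v$, and $\psi_v$ is trivial on their stabilizers in $U_v$. We define functions supported on $U_vs$ and $U_vs'$ by
\[
\Phi_v(us)=\psi_v(u),\qquad\Phi'_v(us')=\psi_v(u)^{-1}.
\]

\begin{lem}\label{ram}
The function $\Phi_v\otimes\Phi'_v$ is supported on regular pairs, has non-zero orbital integrals, and matches itself.
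\end{lem}

\begin{proof}
A computation on Lie algebras gives $U_v=(U_v\cap H_s)(U_v\cap C_v)(U_v\cap H_{s'})$. So each pair in the support is $U_v$-conjugate to some $(s,cs')$ with $c\in U_v\cap C_v$, and $c$ is determined by $f$. This proves the first two assertions. For these pairs the algebra $L$ is the unramified field of degree $n$. The classes of given norm in $B$ then form one coset of $k^\times$, and $\cF$ is the identity on $\mathcal I_f$.
\end{proof}

\subsection{Split places}
Let $v$ be split and $k=F_v^+$. Then $\mathcal X$ is the set of symmetric matrices of square determinant, and $G_v=(GL_n(k)\times k^\times)/k^\times$ acts by $q\mapsto\nu^{-1}gq\,{}^tg$.

Let $A$ be the diagonal torus of $G_v$, and $A^+$ the cone $|t_1|\geq\dots\geq|t_n|$. Let $D$ be the group of diagonal matrices in $\mathcal X$, and $W$ its quotient by scalars and squares. Thus $W$ is the set of $A$-orbits in $D$. The Hilbert symbol is non-degenerate on $W$.

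Fix $h$ such that $1+\varpi^h\cO$ consists of squares. Let $J$ be generated by $A(\cO)$ and the principal congruence subgroup of level $\varpi^h$. Put $\Phi_q=\mathbf 1_{Jq}/\mathrm{vol}(Jq)$. A pair $q,q'\in D$ is \emph{deep} if all $|q_i/q_{i+1}|$ and $|q'_{i+1}/q'_i|$ are sufficiently large. A \emph{diagonal function} is a linear combination of functions $\Phi_q\otimes\Phi_{q'}$ with $(q,q')$ deep.

Let $B^-$ be the lower Borel subgroup. Gaussian elimination gives $Jq=(J\cap B^-)q$, so $tJq\subset Jtq$ for $t\in A^+$. Let $e_J$ be the idempotent of $J$, and put $U_t=e_Jt^{-1}e_J$. For a $J$-invariant function $\varphi$ on $\mathcal X$ we obtain
\begin{equation}\label{U}
(U_t\varphi)(q)=\varphi(tq),\qquad({}^tU_t\varphi)(q')=\varphi(t^{-1}q').
\end{equation}

Define $\eta:W\to W$ by $\eta(x)_{2i-1}=\eta(x)_{2i}=\prod_{l\geq2i}x_l$. It is the projector onto the subgroup $\{x_{2i-1}=x_{2i}\}$ along the subgroup $\{x_{2i}=x_{2i+1},\ x_n=x_1\}$. Let $Q(x)$ be the Weil index of the diagonal form $\langle(-1)^ix_i\rangle$. It is a quadratic form on $W$ whose polar form is the Hilbert symbol, and it is trivial on both subgroups. Hence
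\begin{equation}\label{Q}
Q(x)=(x,\eta x),\qquad(x,\eta y)(y,\eta x)=(x,y).
\end{equation}

\begin{lem}\label{diag}
If $(q,q')$ is deep, then $\Phi_q\otimes\Phi_{q'}$ matches
\[
|W|^{-1/2}\sum_{x\in W}Q(x)\,(x,\eta q)\,(x,\eta q')\ \Phi_{qx}\otimes\Phi_{q'x},
\]
where $x$ runs over fixed representatives in $D$.
\end{lem}

\begin{proof}
Let $N_J^{\pm}$ be the triangular unipotent subgroups of $J$. In the coordinates given by Gaussian elimination, the action map
\[
N_J^-N_J^+\times A(\cO)q\times A(\cO)q'\longrightarrow Jq\times Jq'
\]
is the identity plus a contraction. It is therefore a measure-preserving bijection. So the orbital integral is the indicator function of the orbits of $A(\cO)q\times A(\cO)q'$, times a factor depending only on $\theta=q'/q$.

On these orbits $a=q\,f'(\theta)$, and modulo squares
\[
f'(\theta_i)=\theta_i^{i-1}\prod_{l>i}(-\theta_l)=(-1)^i\eta(\theta)_i .
\]
The kernel of $\cF$ between $q$ and $qx$ is thus $Q(x\,\eta\theta)=Q(x)(x,\eta\theta)$.
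\end{proof}

Let $\chi$ be an unramified character of $A$. Let $\mathcal Z$ and $\mathcal Z'$ be the spaces of functions on $D$ which transform under $A$ by $\chi$ and $\chi^{-1}$. On both spaces put $(\rho(x)Z)(q)=(x,\eta q)Z(qx)$ for $x\in D$.

\begin{lem}\label{swap}
One can identify $\mathcal Z$ and $\mathcal Z'$ with square matrices of size $|W|^{1/2}$ so that
\[
|W|^{-1/2}\sum_{x\in W}Q(x)\,\rho(x)\otimes\rho(x)
\]
takes $Z(i,j)Z'(k,l)$ to $Z(k,j)Z'(i,l)$. If $\chi$ has algebraic values, this can be done over $\Qb$.
\end{lem}

\begin{proof}
We have $\rho(x)\rho(y)=(y,\eta x)\rho(xy)$. By (\ref{Q}) the commutator is the Hilbert symbol. So on $\mathcal Z$ the $\rho(x)$ span a matrix algebra $\mathrm{End}(R)$ of dimension $|W|$. Write $\Gamma_x\in\mathrm{End}(R)$ for $\rho(x)$. Then $\Gamma_x\mapsto\rho(x^{-1})$ defines an action of the same algebra on $\mathcal Z'$, in which $Q(x)\rho(x)$ is $\Gamma_x^{-1}$. Write each space as $R\otimes\C^{|W|^{1/2}}$. The operator becomes $|W|^{-1/2}\sum_x\Gamma_x\otimes\Gamma_x^{-1}$, which is the flip of $R\otimes R$.
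\end{proof}

For a representation $\tau$ of $G_v$, put $\mathcal H(\tau)=\Hom_{G_v}(\tau,C^\infty(\mathcal X))$. A test function defines a linear form on $\mathcal H(\tau)\otimes\mathcal H(\tau^\vee)$, by evaluation of relative characters.

\begin{lem}\label{span}
Let $\tau$ be an irreducible unramified principal series.
\begin{enumerate}
\item Some polynomial in the $U_t$ acts on $\tau^J$ as an operator $\varphi\otimes\varphi'$ of rank one. Here $\varphi\in\tau^J$ and $\varphi'\in(\tau^\vee)^J$ are eigenvectors of the $U_t$ and the ${}^tU_t$, with the same unramified character $\chi$.
\item Every linear form on $\mathcal H(\tau)\otimes\mathcal H(\tau^\vee)$ is given by a diagonal function.
\end{enumerate}
\end{lem}

\begin{proof}
The part of $\tau^J$ on which the $U_t$ are invertible is the Jacquet module. It is generated over $\C[A]$ by the spherical vector, so it is a finite-dimensional quotient ring of $\C[A]$. Multiplication by a generator of a minimal ideal has rank one. This proves (1). The dual Jacquet module is cyclic too, so $\varphi$ is determined by $\chi$ up to a scalar.

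For (2) it suffices, by (\ref{U}), to show that $\ell\in\mathcal H(\tau)$ is zero if $\ell(\varphi)(q)=0$ for all deep $q$; the case of $\tau^\vee$ is symmetric. We realize $\tau$ as induced from a character $(\chi_1,\dots,\chi_n)$ of $B^-$ in such a way that $\varphi$ is the section supported on $B^-J$. Then $\ell$ is an equivariant distribution on $\mathcal X$ for $B^-$. Since $Jq\subset B^-q$, the assumption says that it vanishes on the open orbits.

Any other orbit contains a monomial matrix whose permutation involves a transposition $(i,l)$. Its stabilizer in $B^-$ contains the torus with $z$ in position $i$ and $z^{-1}$ in position $l$. On this torus $\delta_{B^-}^{1/2}$ and the modulus character of the stabilizer differ by $|z|^{\pm1}$, because the contributions of all roots but $e_l-e_i$ cancel. An equivariant distribution on the orbit thus requires $\chi_i/\chi_l=|\cdot|^{\pm1}$. This is excluded by irreducibility.
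\end{proof}

\subsection{Infinite places}
Let $G=GU(n-p,p)/\R^\times$, with $p$ even. Then $\mathcal X=G/H$, where $H$ is the stabilizer of a base point $s_0$. The next lemma follows the method of Sekiguchi \cite{Se}.

\begin{lem}\label{casimir}
An $H$-invariant eigendistribution of the Casimir operator on $\mathcal X$ which vanishes on the regular set is zero.
\end{lem}

\begin{proof}
Stratify $\mathcal X$ by the Jordan type of $\theta=s_0s$. If the distribution is not zero, its support lies in one singular stratum near some point. The complexified conormal space there consists of the symmetric $Y$ which commute with $\theta$ and have trace zero on each generalized eigenspace. The symbol of the Casimir operator is $\tr Y^2$.

Suppose that $\theta$ is not cyclic. Then a generalized eigenspace is an orthogonal sum of two stable subspaces, and a suitable $Y$ which is scalar on both has $\tr Y^2\neq0$. So the Casimir operator raises the transverse order by two, a contradiction.

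Suppose that $\theta$ is cyclic. The characteristic polynomial is then a submersion with locally open orbits in its fibres, and the distribution is locally pulled back from the space of polynomials. As transverse coordinates take the power sums $p_i$, $i\geq2$, of the centred logarithms in each cluster of roots. Give $p_i$ weight $i$. The radial part of the Casimir operator is $\Delta_0$ plus terms of weight greater than $-2$, where $\Delta_0$ is the radial Laplacian of the corresponding traceless symmetric matrices.

The component of lowest weight of the distribution is thus killed by $\Delta_0$. The root multiplicities are $1$, so $\Delta_0$ is formally self-adjoint for the Lebesgue measure in the $p_i$. It is surjective on invariant polynomials, hence injective on the derivatives of the delta function. This is again a contradiction.
\end{proof}

\begin{cor}\label{arch}
We have $\dim\Hom_H(\pi_\ep,\C)\leq1$ for $\ep\in\cE_\sigma$. Choose generators $\ell_\ep,\ell'_\ep$ for $\pi_\ep$ and its dual, and let $t_\ep$ be their relative character. If $\ell_\ep\neq0$, there is a regular test function $\Psi^\ep$ with $t_{\ep'}(\Psi^\ep)=\delta_{\ep\ep'}$ for all $\ep'\in\cE_\sigma$.
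\end{cor}

\begin{proof}
The anti-involution $g\mapsto s_0g^{-1}s_0$ preserves $f$. Up to a scalar it multiplies $a$ by a norm from $L\otimes\C$, which is a square. So it fixes every regular double coset. By Lemma \ref{casimir} it fixes every bi-invariant eigendistribution. The Gelfand--Kazhdan criterion \cite{SZ} then bounds by $1$ the product of the multiplicities of a representation and its dual. This gives the first assertion. The non-zero $t_\ep$ are linearly independent, and by Lemma \ref{casimir} they remain so on the regular set.
\end{proof}

Let $\mathcal D_H\subset\mathcal D$ be the symmetric spaces of $H$ and $G$. The first has half the real dimension of the second. If $p<m$, then $H$ preserves its orientation, because $p$ and $n-p$ are even. If $p=m$, we twist $\cV_\sigma$ by the sign of the multiplier if necessary, so that the product of the orientation and the $O(n)$-fixed vector is $H$-invariant.

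Let $\omega_\ep$ generate the $(\mathfrak g,K)$-cohomology of $\pi_\ep\otimes\cV_\sigma$. Evaluate it on an oriented frame of $\mathcal D_H$, pair with the fixed vector of $\cV_\sigma^\vee$, and apply $\ell_\ep$. We denote the resulting number by $\ell_\ep(\omega_\ep)$.

\begin{lem}\label{thom}
For each even $p\leq m$ there is a test function $\Psi_{[p]}$ with the following properties.
\begin{enumerate}
\item It is killed by the relative characters of unitary representations without cohomology in $\cV_\sigma$. For $\ep$ of signature $p$, if $t_\ep(\Psi_{[p]})\neq0$ then $\ell_\ep(\omega_\ep)\neq0$.
\item We have $t_0(\Psi_{[0]})=1$, and $\Psi_{[0]}$ matches a linear combination of the $\Psi_{[p]}$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a $G$-invariant Thom form of the diagonal of $\mathcal D\times\mathcal D$, with coefficients in $\cV_\sigma\boxtimes\cV_\sigma^\vee$ and supported at bounded distance from the diagonal. Evaluating it on the oriented frames and the fixed vectors $v_0,v_0^\vee$ gives a function in $C_c^\infty(G)$. This defines $\Psi_{[p]}$.

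The Thom form acts as the identity on $(\mathfrak g,K)$-cohomology. A relative character therefore takes on $\Psi_{[p]}$ the value of the pairing between the homology class defined by $\ell$ and the cohomology class defined by $\ell'$. This proves (1), and allows us to normalize $t_0(\Psi_{[0]})=1$.

For regular $g$ in the unitary group, the orbital integral is a non-zero constant times $\langle v_0^\vee,gv_0\rangle$ times the intersection number of $\mathcal D_H$ and $g\mathcal D_H$. The first factor is a function of $f$ independent of $p$. The two cycles meet only if all roots of $f$ lie on the unit circle, and then transversally in one point.

In that case write $g=\mathrm{diag}(e^{\sqrt{-1}\,x_i/2})$ with $x_1<\dots<x_n<x_1+2\pi$. Let $P$ be the set of indices of the negative eigenlines. Up to a factor depending only on $p$, the intersection number is
\[
\prod_{i\notin P,\ j\in P}\mathrm{sgn}\sin\frac{x_i-x_j}2=\pm(-1)^{\sum_{j\in P}j}.
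\]
On the other hand $q^1$ has alternating signs on the eigenlines. So the kernel of $\cF$ between the definite orbit and this one is the Weil index of a form of signature $\pm2\sum_{j\in P}(-1)^j$. It equals $(-1)^{p/2+\sum_{j\in P}j}$. This proves (2).
\end{proof}

\subsection{Period matrices}
For a smooth compactly supported function $\Phi$ on the adelic real structures of $V_I$, put
\[
\Theta_\Phi(g)=\sum_{s\in\mathcal X(F^+)}\Phi(g^{-1}s).
\]
Let $T\supset T_0$ be a finite set of split places. For $v\in T$ the representation $\pi_v$ is generic and unramified. We fix $\varphi_v,\varphi_v',\chi_v$ as in Lemma \ref{span}, over $\Qb$. For deep $q=(q_v)_{v\in T}$ put
\[
\Phi^q=\bigotimes_{v\in T}\Phi_{q_v}\otimes\bigotimes_{v\in S}\Phi_v\otimes\bigotimes_{v\notin S\cup T}\mathbf 1_v .
\]

Let $\ep\in\cE_I$. Let $\varphi_f$ be the product of the $\varphi_v$, the spherical vectors at the other split places, and a generator of $M_\ep$. By Corollary \ref{arch} there is a number $Z_\ep(q)$ such that, for all $\varphi_\infty\in\pi_\ep$ and all $\Phi_\infty$,
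\[
\int_{G_I(F^+)\backslash G_I(\A)}\Theta_{\Phi_\infty\otimes\Phi^q}\cdot(\varphi_\infty\otimes\varphi_f)=Z_\ep(q)\int_{\mathcal X_\infty}\Phi_\infty\cdot\ell_\ep(\varphi_\infty).
\]
Here $\ell_\ep=\bigotimes_\sigma\ell_{\ep_\sigma}$ is viewed as a map to $C^\infty(\mathcal X_\infty)$. We put $Z_\ep=0$ if $M_\ep=0$ or $\ell_\ep=0$. We define $Z'_\ep(q')$ in the same way from the contragredient, using $\varphi'_v$, $\Phi'_v$, $\ell'_\ep$ and the dual generator of $M_\ep^\vee$.

By (\ref{U}) these functions extend to elements of $\bigotimes_T\mathcal Z_v$ and $\bigotimes_T\mathcal Z'_v$. Through Lemma \ref{swap} we view them as matrices, the \emph{period matrices} of $\pi$.

\begin{lem}\label{cycle}
Suppose that $I(\sigma)<m$ for all $\sigma$. There is a $\Qb$-linear map $\mathrm{cyc}$ from $H^{(I)}(\pi)$ to matrices over $\Qb$, compatible with conjugation of the coefficients, whose complexification maps $H_\ep$ onto $\C\cdot\ell_\ep(\omega_\ep)Z_\ep$.
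\end{lem}

\begin{proof}
Each $s\in\mathcal X(F^+)$ has an oriented fixed locus $\mathcal D_s$ in the symmetric space, and a fixed vector $v_s\in\cV^\vee_{\Qb}$ depending algebraically on $s$. For a small level $K$, the sum
\[
\sum_{(s,g)\in G_I(F^+)\backslash(\mathcal X(F^+)\times G_I(\A_f)/K)}\Phi^q(g^{-1}s)\,[\mathcal D_s\times g]\otimes v_s
\]
is a Borel--Moore cycle with algebraic coefficients. Let $\mathrm{cyc}(\xi)(q)$ be its pairing with the compactly supported class obtained by evaluating $\xi$ on the chosen vector of $\pi_{\rm sp}$. For $\xi\in H_\ep$ this is the integral of a rapidly decreasing form. Unfolding $\Theta$ shows that it is $\ell_\ep(\omega_\ep)Z_\ep(q)$ times a non-zero constant independent of $q$.
\end{proof}

For $I=0$ the cycle is finite. So we may normalize $Z_0$ and $Z_0'$ to have algebraic entries, and (NV) is stable under conjugation of $\pi$.

\section{Factorization of the Hodge structures}

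\subsection{Basic lemmas}
We consider adelic test functions $\Psi=\bigotimes_v\Psi_v$ which are basic almost everywhere and equal to $\Phi_v\otimes\Phi'_v$ at each $v\in S$. Put
\[
\mathcal J(\Psi)=\sum_I\int_{G_I(F^+)\backslash G_I(\A)}\ \sum_{s,s'\in\mathcal X(F^+)}\Psi(g^{-1}s,g^{-1}s')\,dg .
\]
By Lemma \ref{ram} only regular pairs contribute. Their stabilizers are finite, of an order $z_f$ depending only on $f$. So the integral converges absolutely and is the finite sum
\begin{equation}\label{geom}
\mathcal J(\Psi)=\sum_f z_f^{-1}\sum_{a\in B/F^{+\times}}\prod_vO_{\Psi_v}(f,a).
\end{equation}
By Lemma \ref{poisson} and Corollary \ref{basic}, $\mathcal J(\Psi)=\mathcal J(\Psi^*)$ whenever $\Psi$ and $\Psi^*$ match at every place.

On the other hand, the series $\Theta_\Phi$ and $\Theta_{\Phi'}$ have uniform moderate growth and are cuspidal by Lemma \ref{type}. So they are square integrable. Parseval's formula gives an absolutely convergent expansion
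\[
\mathcal J(\Psi)=\sum_{\mathfrak c}\mathcal J_{\mathfrak c}(\Psi)
\]
over the equivalence classes $\mathfrak c$ of cuspidal representations. To separate the classes we need the Hecke algebra.

\begin{lem}\label{hecke}
Let $v\notin T_0$ be split, and let $h$ be a spherical Hecke operator at $v$. Then $(h*\mathbf 1_v)\otimes\mathbf 1_v$ matches itself.
\end{lem}

\begin{proof}
The statement is local, so in this proof we may take $\cV$ of even and regular highest weight. At each infinite place take $\Psi_\sigma=\Psi_{[0]}$, and the matching function of Lemma \ref{thom}. Take arbitrary matching regular functions at a finite set of places $S'\supset T_0$, disjoint from $S$ and not containing $v$, and basic functions elsewhere.

By Lemma \ref{thom}(1), finitely many classes contribute at any given level. Since the weight is regular, their base changes are isobaric sums of unitary cuspidal representations. So their split components are generic.

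We claim that $\mathcal J_{\mathfrak c}(\Psi)=\mathcal J_{\mathfrak c}(\Psi^*)$ for each class. Choose disjoint finite sets $T_1,T_2$ of split places outside $S'$, each of which distinguishes $\mathfrak c$ from the other classes of this level and weight. Write $\mathsf L(x,y)$ and $\mathsf R(x,y)$ for the two sides of the claim, with the components at $T_1,T_2$ replaced by $x,y$.

We have $\mathsf L=\mathsf R$ for matching diagonal functions on one or both of the sets $T_i$, with the basic function on the other. Indeed, by Lemma \ref{diag}, translating $q$ by $A^+$ preserves matching. By (\ref{U}) we may therefore insert any polynomial in the $U_t$. An irreducible principal series shares no exponent with another irreducible representation. So some polynomial is the identity on the Jacquet modules of $\mathfrak c$ and kills the finitely many other classes.

By Lemma \ref{span}(2), choose diagonal functions $x,y$ which define the same linear forms as $\mathbf b$ for $\mathfrak c$. Then
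\begin{align*}
\mathsf L(\mathbf b,\mathbf b)&=\mathsf L(x,\mathbf b)=\mathsf R(x^*,\mathbf b)=\mathsf R(x^*,y)\\
&=\mathsf L(x,y^*)=\mathsf L(\mathbf b,y^*)=\mathsf R(\mathbf b,y)=\mathsf R(\mathbf b,\mathbf b).
\end{align*}
This proves the claim.

The operator $h$ acts by a scalar on each class. So $\mathcal J(\Psi)=\mathcal J(\Psi^*)$ remains true if we put $(h*\mathbf 1_v)\otimes\mathbf 1_v$ at $v$ on both sides. Let $O_v$ be the orbital integral of this function. By (\ref{geom}) and Lemma \ref{poisson},
\[
\sum_fz_f^{-1}\sum_a\,(O_v-\cF O_v)(f,a)\prod_{w\neq v}O_{\Psi_w}(f,a)=0 .
\]

Positive definite forms of square determinant exist with any such prescribed localizations at finitely many finite places. By weak approximation for $U(V_0)$, we can therefore approximate a given regular pair at $v$ by a global pair on $V_0$ whose orbital integrals at $S$ and at infinity are non-zero. Enlarge $S'$ so that this pair is integral at the remaining places. Then choose the functions at $S'$, enlarging it again if needed, so that only the orbits which are everywhere locally equal to this one survive. We obtain $O_v=\cF O_v$ at this pair. Both sides are locally constant, and the lemma follows.
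\end{proof}

\subsection{Relation of the periods of different signatures}
Fix $\sigma$. For $\ep\in\cE_\sigma$ with $\ep\neq0$, take $\Psi^\ep$ from Corollary \ref{arch}, or $\Psi^\ep=0$ if $\ell_\ep=0$. Put $\Psi^0=\Psi_{[0]}$. Choose matching functions $\Psi^{\ep*}$, using Lemma \ref{thom} for $\ep=0$, and put
\[
c_\sigma(\ep',\ep)=t_{\ep'}(\Psi^{\ep*}).
\]
For $\ep,\ep'\in\cE$ put $c(\ep',\ep)=\prod_\sigma c_\sigma(\ep'_\sigma,\ep_\sigma)$.

\begin{thm}\label{relation}
Under Hypothesis \ref{hyp}, for every $\ep\in\cE$ we have
\[
Z_\ep(i,j)\,Z'_\ep(k,l)=\sum_{\ep'\in\cE}c(\ep',\ep)\,Z_{\ep'}(k,j)\,Z'_{\ep'}(i,l).
\]
Consequently $\rk Z_\ep\cdot\rk Z'_\ep\leq2^{(n-2)d}$.
\end{thm}

\begin{proof}
Let $\Psi$ be $\bigotimes_\sigma\Psi^{\ep_\sigma}$ at infinity, a diagonal function at $T$, and basic outside $S\cup T$. Let $\Psi^*$ be the matching function. By Lemma \ref{hecke},
\[
\sum_{\mathfrak c}h(\mathfrak c)\big(\mathcal J_{\mathfrak c}(\Psi)-\mathcal J_{\mathfrak c}(\Psi^*)\big)=0
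\]
for every spherical Hecke operator $h$ at the split places outside $T$. The sum converges absolutely, and these operators form an algebra which is stable under adjoints and separates the classes. By the Stone--Weierstrass theorem each term vanishes.

Take for $\mathfrak c$ the class of $\pi$. At $T$, take the combination of translates of $\Phi_q\otimes\Phi_{q'}$ given by the polynomials of Lemma \ref{span}(1). By Lemma \ref{mult} and the definition of the period matrices,
\[
\mathcal J_{\mathfrak c}(\Psi)=Z_\ep(q)Z'_\ep(q').
\]
By Lemma \ref{diag}, $\mathcal J_{\mathfrak c}(\Psi^*)$ is the value at $(q,q')$ of the operator of Lemma \ref{swap}, taken at all places of $T$, applied to $\sum_{\ep'}c(\ep',\ep)Z_{\ep'}\otimes Z'_{\ep'}$. This proves the identity.

Now view both sides as matrices with row index $(k,j)$ and column index $(l,i)$. We get
\begin{equation}\label{kron}
Z'_\ep\otimes{}^tZ_\ep=\sum_{\ep'\in\cE}c(\ep',\ep)\ z_{\ep'}\cdot{}^tz'_{\ep'},
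\end{equation}
where $z_{\ep'}$ and $z'_{\ep'}$ are the column vectors formed by the entries of $Z_{\ep'}$ and ${}^tZ'_{\ep'}$. The left side has rank $\rk Z_\ep\cdot\rk Z'_\ep$. The right side is a sum of $2^{(n-2)d}$ matrices of rank at most one.
\end{proof}

\subsection{Factorization}

\begin{thm}\label{main}
Assume Hypothesis \ref{hyp} and (NV). Let $I$ be a signature with $I(\sigma)<m$ for all $\sigma$. Then $H^{(I)}(\pi)$ has dimension $\prod_\sigma\binom n{I(\sigma)}$, and there is an isomorphism
\[
\mu:\bigotimes_{\sigma\in\Sigma}H^{(I_\sigma)}(\pi)\xrightarrow{\ \sim\ }H^{(I)}(\pi)
\]
of rational Hodge structures with coefficients in a number field.
\end{thm}

\begin{proof}
Let $\mathsf M_\ep$ denote the matrix (\ref{kron}). By (NV), $\mathsf M_0$ has rank $\#\cE$. This has three consequences:
\begin{enumerate}
\item the $Z_{\ep}$ are linearly independent, and in particular $M_\ep\neq0$ for all $\ep$;
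\item the $Z'_{\ep}$ are linearly independent;
\item $c(\ep,0)\neq0$ for all $\ep$.
\end{enumerate}
The first gives the dimension. By (3) and Lemma \ref{thom}, $\ell_\ep(\omega_\ep)\neq0$. So the map $\mathrm{cyc}$ of Lemma \ref{cycle} is injective and takes $H_\ep$ onto $\C Z_\ep$.

By (\ref{kron}), the image of $\mathsf M_\ep$ lies in that of $\mathsf M_0$, and its kernel contains that of $\mathsf M_0$. Since $Z_\ep$ and $Z_\ep'$ are not zero, the same inclusions hold for each of the two tensor factors. We can therefore define endomorphisms
\[
g_\ep={}^tZ_\ep\,({}^tZ_0)^{-1},\qquad g'_\ep=Z'_\ep\,(Z'_0)^{-1}
\]
of the images of ${}^tZ_0$ and $Z'_0$. The operator $g'_\ep\otimes g_\ep=\mathsf M_\ep\mathsf M_0^{-1}$ is diagonal in the basis $(z_{\ep'})$, with eigenvalues
\[
\frac{c(\ep',\ep)}{c(\ep',0)}=\prod_\sigma\frac{c_\sigma(\ep'_\sigma,\ep_\sigma)}{c_\sigma(\ep'_\sigma,0)} .
\]
Let $\ep(\sigma)\in\cE$ be equal to $\ep$ at $\sigma$ and to $0$ elsewhere. The last formula shows that
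\[
g'_\ep\otimes g_\ep=\prod_\sigma g'_{\ep(\sigma)}\otimes g_{\ep(\sigma)} .
\]
The left side is not zero. Fixing an order $\sigma_1,\dots,\sigma_d$ on $\Sigma$, we conclude that
\begin{equation}\label{prod}
g_{\ep(\sigma_1)}\cdots g_{\ep(\sigma_d)}\in\C^\times g_\ep .
\end{equation}

For a class $\xi$ put $g(\xi)={}^t\mathrm{cyc}(\xi)\,({}^tZ_0)^{-1}$. This map is injective, and it is defined over $\Qb$ because $Z_0$ has algebraic entries. By (\ref{prod}), the $\Qb$-linear map
\[
\xi_1\otimes\dots\otimes\xi_d\longmapsto g(\xi_1)\cdots g(\xi_d)
\]
takes the line $\bigotimes_\sigma H_{\ep(\sigma)}$ onto $g(H_\ep)$, for each $\ep\in\cE_I$. So there is a unique $\Qb$-linear isomorphism $\mu$ with
\[
g\big(\mu(\xi_1\otimes\dots\otimes\xi_d)\big)=g(\xi_1)\cdots g(\xi_d).
\]
It takes $\bigotimes_\sigma H_{\ep(\sigma)}$ to $H_\ep$, and these two lines have the same Hodge type.

Finally, $\mu$ is defined by cycles and algebraic data alone. Its conjugate under an automorphism $\tau$ of $\Qb$ is the map $\mu$ attached to $\pi^\tau$ and the conjugate data, which also satisfy (NV). So all conjugates of $\mu$ respect the Hodge decompositions.
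\end{proof}

\begin{thebibliography}{KMSW}
\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.
\bibitem[Cl]{Cl} L. Clozel, The fundamental lemma for stable base change, \emph{Duke Math. J.} 61 (1990).
\bibitem[GHL]{GHL} H. Grobner, M. Harris and J. Lin, Factorization of periods, construction of automorphic motives and Deligne's conjecture over CM-fields, arXiv:2509.02303.
\bibitem[GWZ]{GWZ} M. Groechenig, D. Wyss and P. Ziegler, Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration, \emph{Invent. Math.} 221 (2020).
\bibitem[Ha]{Ha} M. Harris, $L$-functions of $2\times2$ unitary groups and factorization of periods of Hilbert modular forms, \emph{J. Amer. Math. Soc.} 6 (1993).
\bibitem[IP]{IP} A. Ichino and K. Prasanna, Hodge classes and the Jacquet--Langlands correspondence, \emph{Forum Math. Pi} 11 (2023).
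\bibitem[Ja]{Ja} H. Jacquet, Repr\'esentations distingu\'ees pour le groupe orthogonal, \emph{C. R. Acad. Sci. Paris} 312 (1991).
\bibitem[KMSW]{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin and P.-J. White, Endoscopic classification of representations: inner forms of unitary groups, arXiv:1409.3731.
\bibitem[Ko]{Ko} W. Kohnen, Fourier coefficients of modular forms of half-integral weight, \emph{Math. Ann.} 271 (1985).
\bibitem[Lin]{Lin} J. Lin, Factorization of arithmetic automorphic periods, preprint, 2017; rewritten as Factorization of global arithmetic automorphic periods on unitary groups, arXiv:2612.44046.
\bibitem[NS]{NS} J. Nekov\'a\v{r} and A. J. Scholl, Introduction to plectic cohomology, \emph{Contemp. Math.} 664 (2016).
\bibitem[Oda]{Oda} T. Oda, \emph{Periods of Hilbert modular surfaces}, Birkh\"auser, 1982.
\bibitem[OD]{OD} E. M. O'Dorney, Reflection theorems of Ohno--Nakagawa type for quartic rings and pairs of $n$-ary quadratic forms, arXiv:2204.10924.
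\bibitem[Ra]{Ra} D. Ramakrishnan, A theorem on $GL(n)$ \`a la Tchebotarev, arXiv:1806.08429.
\bibitem[Se]{Se} J. Sekiguchi, Invariant spherical hyperfunctions on the tangent space of a symmetric space, \emph{Adv. Stud. Pure Math.} 6 (1985).
\bibitem[Sh]{Sh} G. Shimura, Algebraic relations between critical values of zeta functions and inner products, \emph{Amer. J. Math.} 105 (1983).
\bibitem[SZ]{SZ} B. Sun and C.-B. Zhu, A general form of Gelfand--Kazhdan criterion, \emph{Manuscripta Math.} 136 (2011).
\bibitem[Yo]{Yo} H. Yoshida, On a conjecture of Shimura concerning periods of Hilbert modular forms, \emph{Amer. J. Math.} 117 (1995).
\end{thebibliography}

\end{document}
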